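\documentclass{article}
\usepackage{times,amssymb,amsthm,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\fl}{\mathrm{flow}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\din}{D^{\mathrm{in}}}
\newcommand{\dout}{D^{\mathrm{out}}}

\begin{document}
\title{A polynomial-time approximation scheme for Euclidean\\ buy-at-bulk network design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized approximation scheme for multicommodity buy-at-bulk network design in the Euclidean plane. Each of $n$ pairs of points must be joined by a path, and a segment shared by $x$ paths costs $f(x)$ per unit length, where $f$ is an arbitrary nondecreasing concave function. The scheme finds a $(1+\eps)$-approximation in time $C(\eps)\,n^{O(1)}$. Multicommodity rent-or-buy is a special case.
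\end{abstract}

\section{Introduction}

\subsection{Result and background}

An instance of \emph{buy-at-bulk network design} consists of $n$ pairs of \emph{terminals} in the plane and a nondecreasing concave function $f$ with $f(0)=0$, given by its values on $0,\dots,n$. A \emph{routing} joins each pair by a polygonal path, which may bend anywhere. The \emph{flow} at a point is the number of paths through it. The \emph{cost} of the routing is the integral of $f(\fl)$ along the union of the paths, and $\OPT$ is the infimum of this cost. Pairs may be repeated, so polynomially bounded integer demands are covered. We prove the following.

\begin{theorem}\label{thm:main}
There is a randomized algorithm for buy-at-bulk network design in the Euclidean plane that runs in time $C(\eps)\,n^{O(1)}$ and, with probability at least $1/2$, returns a routing of cost at most $(1+\eps)\OPT$. The exponent does not depend on $\eps$ or $f$.
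\end{theorem}

Networks in the plane with concave link costs go back to Gilbert~\cite{Gil}, and Salman et al.~\cite{SCRS} gave approximation algorithms for a single sink. In general graphs, tree embeddings give an $O(\log n)$-approximation~\cite{AA,FRT}, and a constant factor is ruled out under a standard complexity assumption~\cite{And}. Constant factors are known for a single sink~\cite{GMM} and for \emph{rent-or-buy}, where $f(x)=\min(x,M)$~\cite{KGR}.

In the plane, Czumaj et al.~\cite{CCG} gave quasi-polynomial-time schemes for variants with polynomial total demand in which sources are not paired with sinks. They buy capacity in whole cables. That cost is within a factor of two of a concave function, so in their cost model Theorem~\ref{thm:main} gives a $(2+\eps)$-approximation for arbitrary pairs. For general concave $f$ and arbitrary pairs we know of no earlier polynomial-time guarantee of constant ratio in the plane. We know of no earlier approximation scheme even for rent-or-buy.

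The closest work concerns Steiner forest, the case $f(x)=1$ for $x\ge1$. Borradaile, Klein and Mathieu~\cite{BKM} gave an approximation scheme for it in the plane. Their analysis was simplified in~\cite{BH}, and schemes followed for planar graphs~\cite{BHM} and doubling metrics~\cite{CHJ,BG}. Not every generalization admits a scheme: Euclidean prize-collecting Steiner forest is APX-hard~\cite{BCE}. Recent schemes for capacitated vehicle routing~\cite{Sit,FGM} concern many paths in the plane, but all of them leave one depot and they do not share costs.

\subsection{Recursive dissection}

Arora's method~\cite{Aro} (see also Mitchell~\cite{Mit}) encloses the input in a randomly shifted square and cuts it recursively into quarters. One shows that a near-optimal solution crosses the boundary of each square at few points, and finds such a solution by dynamic programming.

For tours and trees, crossings are removed by patching. Flow cannot be patched away. We can afford to reroute it through about $\log n$ points per square, but a table that records the distances between these points has superpolynomial size. We will use only $(\log\log n)^{O(1)}$ points. Where $f$ bends, lighter crossings are merged into heavier ones and the economy of scale pays for the move. Where $f$ is nearly linear there is no such economy, but paths can then be straightened, and a straight path need not be tracked through the small squares that it crosses.

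\subsection{Small dynamic programming table}

A second obstacle is that the table cannot say which exit each terminal of a square uses. The key idea of~\cite{BKM} is to divide the square into \emph{cells} and to buy cheap connections, after which the terminals of a cell that leave the square are interchangeable. The table then records one choice per cell.

In Steiner forest any connection will do. In buy-at-bulk a detour is paid for by every path that takes it, at a price that depends on the cables used. We therefore prove a quantitative form of the cell idea. After a cheap augmentation, two long paths that pass close to each other are joined by a walk whose price is comparable to the price they pay anyway at that scale (Lemma~\ref{lem:shortcut}). Consequently, at a sparse sequence of scales, all long paths that start in a cell can be made to visit one \emph{hub}.

Several other ingredients are borrowed. Guessing distances outside a square comes from Arora, Raghavan and Rao~\cite{ARR}. Setting aside badly cut demands follows Cohen-Addad, Feldmann and Saulpic~\cite{CFS}. The random choice of scales is Baker's shifting~\cite{Bak}. Lemma~\ref{lem:planar} is the planar spanner argument of Alth\"ofer et al.~\cite{ADD}, in the form given by Klein~\cite{Kle}. The merging of crossings combines Arora's bottom-up charging with union by size.

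\paragraph{Basic notation and definitions}
The two terminals of a pair are \emph{mates}, and $\ell$ denotes the distance between them. Logarithms have base two. We take $1/\eps\ge4$ to be a power of two and set
\[
\eta=\eps^4,\qquad B=2^{1/\eta^2},\qquad \Omega=200B/\eta .
\]
Let $\Lambda$ be the least power of two that is at least $\log^4 n$, and let $\delta$ be the greatest power of two that is at most $\eps^2/\log^2\Lambda$. We treat $n$ as an upper bound on the number of pairs, extending $f$ by a constant if necessary, so we may assume that $n$ exceeds any given function of $\eps$. The notation $O(\cdot)$ hides absolute constants and $O_\eps(\cdot)$ hides functions of $\eps$. A cost is \emph{negligible} if its expectation is $O_\eps(\OPT/\log n)$. We use the real RAM model.

\section{The algorithm}

The algorithm rounds the instance and replaces $f$ by a few cable types. It then draws a random dissection, routes the pairs that are cut badly in a crude way, labels the remaining terminals, and runs a dynamic program. We will show that the expected cost is $(1+O(\eps))\OPT$.

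\subsection{Discretize and partition}

Scale $f$ so that $f(1)=1$. Then $1\le f(x)\le x$ for $1\le x\le n$. If $\Delta$ is the largest distance between mates, then $\Delta\le\OPT\le n\Delta$. Scale the plane so that $\Delta=n/\eps$ and move each terminal to the nearest integer point. This changes costs by $O(n)=O(\eps\,\OPT)$. Discard pairs whose terminals now coincide.

A near-optimal routing has total length at most $3n\Delta$. Link terminals that are within distance $6n\Delta$. Paths of different components of this graph do not meet, so we solve each component separately. From now on the terminals are integer points in a bounding box of side $n^{O(1)}$, and $\OPT\ge1$.

\subsection{Choose cable types}

A cable of \emph{type} $i$ has \emph{fixed cost} $a_i=\eps(1+\eps)^i$ and \emph{rate} $r_i$, both per unit length. Here $r_i$ is the least $r\ge\eps/n$ such that $a_i+rx\ge f(x)$ for $x=1,\dots,n$. We use the $O(\eps^{-1}\log n)$ types up to the first with $a_i\ge n$. The rates are nonincreasing in $i$ and at most $1$.

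At an integer $x\le n$ the function $f$ has a supporting line $a+rx$ with $0\le a\le n$ and $r\ge0$. Rounding $a$ up to some $a_i$ shows that
\[
f(x)\le\min_i\,(a_i+r_ix)\le(1+\eps)f(x)+2\eps .
\]
We therefore \emph{replace} $f$ by $\min_i(a_i+r_ix)$ for all real $x>0$, keeping $f(0)=0$. A type attaining the minimum is \emph{best} for $x$. The new $f$ is nondecreasing, concave and subadditive, and the average price $\bar f(x)=f(x)/x$ is nonincreasing.

A \emph{network} is a graph whose edges are segments with types. Its fixed cost is the sum of $a_i\cdot\len$ over its edges. The \emph{weight} of a walk is the sum of $r_i\cdot\len$ over its steps. Given walks for the pairs, count flow with multiplicity. Their cost is then at most the fixed cost of the network plus their total weight. Equality holds for the union of the walks when each edge has the best type for its flow. Erasing loops never increases cost.

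We will use the following lower bound several times.

\begin{lemma}\label{lem:pack}
Let the pairs be joined by walks of cost $Z$, and let $\rho>0$ and $m\ge1$. Mark at most $j$ points on the walk of each pair with $\ell\ge\rho/m$. If $Y(b)$ is the number of marks in box $b$ of a grid of side $\rho$, then $\sum_b\rho f(Y(b))=O(jmZ)$.
\end{lemma}
\begin{proof}
Suppose $y$ pairs have a mark in $b$. Each has a terminal at distance at least $\ell/2$ from its mark. Its walk therefore contains a simple path of length at least $\rho/(2m)$ in the concentric box of side $3\rho$. These $y$ paths put flow at most $y$ on any point, so they cost at least $\bar f(y)\,y\rho/(2m)=f(y)\rho/(2m)$. Finally $f(Y(b))\le jf(y)$, and each point lies in $O(1)$ enlarged boxes.
\end{proof}

\subsection{Dissect}

Place the bounding box in $[0,L)^2$, where $L=n^{O(1)}$ is a power of two. The root square is $[0,2L)^2$ translated by a uniformly random vector in $(-L,0]^2$. Dissect it down to \emph{leaves} of side $\lambda$, a power of two close to $n^{-C}$. The absolute constant $C$ is fixed in Section~\ref{sec:ports}. There are $n^{O(1)}$ squares and $O(\log n)$ scales. The \emph{corner} of a square is its lower left corner.

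For each power of two $\rho\le L$, including those below $\lambda$, the shift determines a grid of side $\rho$. We call its lines \emph{$\rho$-lines}. They are uniformly shifted, so a segment of length $l$ crosses them at most $2l/\rho$ times in expectation. We ignore coincidences of probability zero.

The boundary of a square $c$ of side $\rho$ is divided into $4/\delta$ \emph{port intervals} of length $\delta\rho$. The \emph{lattice} of $c$ is the set of all vertices of the grid of side $\delta\rho$. Larger squares have coarser lattices. We will use the following observation.
\begin{quote}
$(*)$ An axis-parallel square that contains no lattice point of $c$ has side less than $\delta\rho$ and meets at most one port interval of $c$.
\end{quote}

\subsection{Set aside exposed pairs}

The \emph{box} of a pair is the square of side $\Omega\ell$ centered at its first terminal. The pair is \emph{exposed} if its box meets a $\rho$-line with $\rho\ge\Lambda\ell$.

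Say that a pair has class $j$ if $2^j\le\ell<2^{j+1}$. We route an exposed pair of class $j$ as follows. From each terminal, visit the corners of the boxes containing it in the unshifted grids of side $1,2,\dots,2^j$. Join the two final corners by a segment.

\begin{lemma}\label{lem:exposed}
The cost of routing the exposed pairs is negligible.
\end{lemma}
\begin{proof}
Fix $i\le j$ and a box of side $2^i$ containing $x$ terminals of class $j$. The $O(1)$ segments by which they leave its corner cost $O(2^if(x))$. These are used only if a $\rho$-line with $\rho\ge\Lambda2^j$ passes within $O(\Omega2^j)$ of the box, which has probability $O(\Omega/\Lambda)$. By Lemma~\ref{lem:pack} the expected sum over boxes is $O(\Omega\,\OPT/\Lambda)$. There are $O(\log^2n)$ choices of $(i,j)$.
\end{proof}

A terminal of an unexposed pair is \emph{active} in a square that contains it but not its mate. A side of such a square separates the mates. Hence
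\begin{equation}\label{eq:active}
\text{a terminal is active only in squares of side less than }\Lambda\ell .
\end{equation}

\subsection{Designate cells and labels}

The remaining steps are run for each $\theta\in\{2,4,\dots,B\}$, and the best result is kept. Let $w_0=1$ and $w_k=\theta B^{k-1}$ for $k\ge1$. The \emph{$k$-cell} of a terminal $s$, for $k\ge1$, is the box containing $s$ in the unshifted grid of side $w_k$. Its \emph{range} is the concentric square of side $\Omega w_k$. The $0$-cell of $s$ and its range are both the point $s$. The index $k$ is \emph{open} for a pair if $k=0$ or $\ell>24w_k/\eta$.

Let $\rho^*(s)$ be the largest $\rho\ge1$ such that $s$ is active in a square of side $\rho$ and lies within distance $\rho/\Lambda$ of its lattice. Put $\rho^*(s)=0$ if there is none. If $s$ is active in a square $c$ of side $\rho$, its \emph{label} in $c$ is given by the first rule that applies.
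\begin{enumerate}
\item (\emph{corner label}) If $\rho\le\rho^*(s)$, it is the dissection square of side $\min(\rho,\rho^*(s)/\Lambda)$ containing $s$.
\item (\emph{interval label}) If the box of the pair contains no lattice point of $c$, it is the port interval of $c$ that this box meets.
\item (\emph{cell label}) Otherwise it is the $k$-cell of $s$, for the largest open $k$ whose range contains no lattice point of $c$. The index $k=0$ always qualifies.
\end{enumerate}
Call a $k$-cell \emph{relevant} to $c$ if $\rho/(\Omega^2\Lambda)<w_k\le\Lambda\rho$, its range meets $c$, and it lies within distance $\Omega^2w_k$ of the lattice of $c$.

\begin{lemma}\label{lem:labels}
\begin{enumerate}
\item[(a)] A cell label of $c$ is relevant to $c$, unless it is a $0$-cell and $\rho<1/\Lambda$.
\item[(b)] A square has $O_\eps(\delta^{-2}\log\Lambda)$ relevant cells and labels.
\item[(c)] As the square grows, a terminal has first corner labels, then cell labels with nondecreasing $k$, and then interval labels. Mates have interval labels at the same scales.
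\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $s$ have a $k$-cell label. If $k+1$ is open, the range of the $(k+1)$-cell contains a lattice point. Otherwise $\ell\le\Omega w_k$, and the box of the pair contains one. Either way $s$ is within $\Omega^2w_k$ of the lattice. Since rule 1 does not apply, $\rho/\Lambda<\Omega^2w_k$. For $k\ge1$, $(*)$ gives $w_k<\delta\rho$.

(b) There are $O_\eps(\log\Lambda)$ values of $k$ to consider. If $w_k\ge\delta\rho$, only $O_\eps(\delta^{-2})$ ranges meet $c$. Otherwise each relevant cell is one of $O_\eps(1)$ cells near one of $O_\eps(\delta^{-2})$ lattice points. A corner label other than $c$ has $\rho\le\rho^*<\Lambda\rho$. For each such $\rho^*$ it is one of $O(1)$ squares near one of $O(\delta^{-2})$ lattice points. There are $4/\delta$ port intervals, and a square with $\rho<1/\Lambda$ contains at most one integer point.

(c) The lattices are nested, so the conditions in rules 2 and 3 persist as the square grows. If $\rho\le\rho^*(s)$, then $s$ is within $\rho^*(s)/\Lambda$ of the lattice, which is less than $\ell$ by~\eqref{eq:active}. The box of the pair then contains a lattice point. So rule 1 never preempts rule 2, whose condition is the same for both mates.
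\end{proof}

\subsection{Solve via dynamic programming}

The labels depend only on the input, the shift and $\theta$. The dynamic program builds a network and sends all terminals with the same label in a square through the same vertex. Each unexposed pair is finally routed along a minimum-weight path of that network.

\section{The Dynamic Program}

\subsection{The dynamic programming algorithm}

\subsubsection*{Conforming solutions}
Let $\tau=O_\eps(\delta^{-2}\log\Lambda)=O_\eps((\log\log n)^5)$ be a sufficiently large multiple of the bound in Lemma~\ref{lem:labels}(b). A \emph{conforming solution} is a network with the following properties.
\begin{itemize}
\item (\emph{port property}) Every vertex is a \emph{port} of exactly one square. A square of side $\rho$ has at most $\tau$ ports, placed at grid points of spacing $\rho/\Lambda^3$ in its closure. Distinct ports may have the same position. The root has no ports, and each leaf has a port at its corner. Every edge \emph{belongs} to a square and joins two ports of that square or of its children.
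\item (\emph{cell property}) Each label of a square is assigned a port of that square, called its \emph{stop}.
\end{itemize}
The \emph{itinerary} of an unexposed pair $(s,t)$ begins at the corner port of the leaf of $s$. It lists the stops of $s$ in the squares where $s$ is active, from smallest to largest, then those of $t$ from largest to smallest. It ends at the corner port of the leaf of $t$. The \emph{value} of the solution is its fixed cost plus the sum of the distances, by weight, between consecutive entries of all itineraries. The value bounds the cost of routing these pairs between their leaf corners.

\begin{theorem}[Structure Theorem]\label{thm:structure}
For some $\theta$, the least value of a conforming solution is at most $(1+O(\eps))\OPT$ in expectation over the shift.
\end{theorem}

We prove this in Section~\ref{sec:structure}. The present section proves the following.

\begin{theorem}\label{thm:dp}
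A conforming solution of value at most $1+O(\eps)$ times the least value can be found in time $n^{O(1)}$.
\end{theorem}

\subsubsection*{Indices of the table: configurations}
Let $J=O(\log n)$ be the number of levels of the dissection. A \emph{configuration} of a square consists of its ports, its stops, and two matrices $\din,\dout$ indexed by its ports. An entry is $0$, $\infty$, or a power of $1+\eps/J$ between $n^{-O(1)}$ and $n^{O(1)}$. This range covers all possible distances. The matrix $\din$ bounds distances that use only edges belonging to the square or its descendants. The matrix $\dout$ is a promised bound on distances in the whole network.

\subsubsection*{Consistent configurations}
Take configurations of $c$ and its children, and a set $F$ of typed edges on their ports. Among parallel edges only one of least rate is needed. Let $d^{\mathrm{in}}$ be the shortest-path distance obtained from $F$ and the children's matrices $\din$. Let $d$ be the distance obtained when the matrix $\dout$ of $c$ is available as well. The choice is \emph{consistent} if $\din\ge d^{\mathrm{in}}$ on the ports of $c$, and $\dout\ge d$ on the ports of each child.

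The \emph{travel} at $c$ is the sum under $d$ of the itinerary steps of three kinds: from a stop in a child to a stop in $c$, between stops in two children, and, if $c$ is a leaf, from its corner to its stops.

\subsubsection*{Dynamic programming procedure}
We call the following on all squares, bottom up.
\begin{tabbing}
\textsc{Populate}$(c)$\\
\quad\=For each configuration $\kappa$ of $c$, set $\mathrm{DP}_c[\kappa]$ to the minimum of\\
\>\qquad$\sum_i\mathrm{DP}_{c_i}[\kappa_i]+(\text{fixed cost of }F)+(\text{travel at }c)$\\
\>over all edge sets $F$ and configurations $\kappa_i$ of the children $c_i$ that are consistent with $\kappa$.
\end{tabbing}

\subsection{Running time}
A port has $O(\Lambda^6)$ positions, a label has $\tau$ possible stops, and a matrix entry or an edge has $O_\eps(\log^2n)$ possible values. Each square therefore has $2^{O_\eps(\tau^2\log\log n)}\le n$ choices, and each is evaluated in polynomial time. The total time is $n^{O(1)}$.

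\subsection{Correctness (proof of Theorem~\ref{thm:dp})}

\paragraph{Soundness} Trace back the choices from the root. By induction upward, each $\din$ bounds the true inner distances. By induction downward, each $\dout$ and each $d$ bounds the true distances in the whole network. Every step of every itinerary is counted in the travel of exactly one square. The resulting solution thus has value at most the root entry.

\paragraph{Completeness} Take a conforming solution. Define each $\din$ bottom up by rounding $d^{\mathrm{in}}$ up. Then define each $\dout$ top down by rounding $d$ up. These configurations are consistent. The ports of a square separate the ports of its descendants from the rest of the network, so without rounding we would obtain the true distances. With rounding, distances grow by a factor of at most $(1+\eps/J)^{2J}=1+O(\eps)$. The root entry is thus at most $1+O(\eps)$ times the value. \qed

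\section{Proof of the Structure Theorem (Theorem~\ref{thm:structure})}\label{sec:structure}

We transform a near-optimal routing in three steps. The first makes the paths visit hubs and does not depend on the shift. The second establishes the port property. The third uses the hubs to establish the cell property.

Start with a routing of cost at most $\OPT+\eps$, projected into the bounding box. Give its edges their best types and reroute along minimum-weight paths, breaking ties consistently. Any two paths now meet in a single subpath, so there are $O(n^2)$ branch points. The flow is constant on each stretch between branch points and terminals. Replace each such stretch by a segment, subdivide at crossings, erase loops, and again assign best types. We obtain a plane network $N$ with $n^{O(1)}$ vertices and a simple path for each pair. Its fixed cost plus the total weight of the paths is at most $\OPT+\eps$.

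\subsection{The Hub Property}

We use the theorem of Keil and Gutwin~\cite{KG} that every finite planar point set has a Delaunay triangulation in which any two points are joined by a path of length at most $2.42$ times their distance.

\begin{lemma}\label{lem:planar}
Let $U$ be a connected union of segments, $S\subset U$ a finite set containing their endpoints, and $K>1$. We can add polynomially many segments, of total length at most $2\len(U)/(K-1)$, so that any $x,y\in S$ are joined by a path of length at most $3K|x-y|$.
\end{lemma}
\begin{proof}
Overlay $U$ with such a triangulation of $S$. All vertices of this plane graph lie on $U$, so it has a spanning tree $T\subseteq U$. The other edges are dual to a spanning tree of the faces, which we root at the outer face.

We assign to each edge $e$ a walk $w(e)$ between its ends. For $e\in T$ let $w(e)=e$. Process the other edges from the leaves of the dual tree upward. Let $w'(e)$ be the concatenation of the walks assigned to the other edges around the face below $e$. If $\len(w'(e))>K\len(e)$, add $e$ and put $w(e)=e$. Otherwise put $w(e)=w'(e)$. In both cases $\len(w(e))\le K\len(e)$, which gives the bound on distances.

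Now sum $\len(w'(e))-\len(w(e))$ over $e\notin T$. Each edge of $T$ occurs at most twice around faces, and each other edge occurs in at most one $w'$. So the sum is at most $2\len(T)$. It is also at least $K-1$ times the added length.
\end{proof}

An \emph{escape of radius $R$} is a simple path of $N$ whose ends are at distance at least $R$.

\begin{lemma}\label{lem:shortcut}
Given polynomially many escapes, we can add polynomially many cables to $N$, of fixed cost $O(\eps\,\OPT)$, so that the following holds. If two of the escapes have radius $R$ and weight at most $\phi$, and their starting points are within distance $\eta R$, then these points are joined by a walk of length at most $16R$ and weight at most $17\phi/\eta$.
\end{lemma}
\begin{proof}
Let $G_i$ consist of the edges of $N$ of type at least $i$. An escape of radius $R$ is \emph{$i$-good} if its edges outside $G_i$ have total length at most $\eta R$. For each $i$ we run the following procedure, which lays only cables of type $i$.
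\begin{enumerate}
\item Consider the $i$-good escapes by decreasing radius $R$. Select an escape if its edges in $G_i$ that lie on no previously selected escape have length at least $\sqrt\eta R$. Lay cable along its edges outside $G_i$.
\item Call two components of the union of the selected escapes adjacent if they have vertices at distance at most $5\sqrt\eta$ times the smaller of their diameters. Lay such connections along a spanning forest of this adjacency graph.
\item Apply Lemma~\ref{lem:planar} with $K=1/\sqrt\eta$ to each resulting connected set and its vertices.
\end{enumerate}
Step 1 lays length at most $\sqrt\eta\,\len(G_i)$. In step 2, root the forest and charge each connection to the diameter of its child. This gives length $O(\sqrt\eta)\len(G_i)$, and step 3 obeys the same bound. Since the $a_i$ increase geometrically, $\sum_ia_i\len(G_i)$ is $O(1/\eps)$ times the fixed cost of $N$. The new fixed cost is thus $O(\sqrt\eta/\eps)\OPT=O(\eps\,\OPT)$.

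Now take two escapes as in the statement, starting at $x$ and $y$. Let $i$ be the least type with $r_i\le\phi/(\eta R)$. It exists because some edge of each escape has rate at most $\phi/R$. Edges of smaller type have rate above $\phi/(\eta R)$, so both escapes are $i$-good.

If the escape from $x$ was not selected, all but $(\sqrt\eta+\eta)R$ of its length lies on selected escapes of radius at least $R$. Whether or not it was selected, it therefore reaches, within length $2\sqrt\eta R$, a vertex $x'$ in a component of diameter at least $R$. Define $y'$ likewise. Then $|x'-y'|\le5\sqrt\eta R$, so step 2 connects $x'$ to $y'$. Step 3 joins them by a path of length at most $15R$ on cables of rate at most $r_i$. Its weight is at most $15\phi/\eta$. The walks from $x$ to $x'$ and from $y'$ to $y$ add weight at most $2\phi$ and length at most $R$.
\end{proof}

\begin{lemma}[Hub Property]\label{lem:hubs}
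For some $\theta$ there are \emph{hubs} $h(q)$ for the cells $q$, with $h(q)=q$ for $0$-cells, and walks for the pairs, with the following properties. The walks have $n^{O(1)}$ vertices, lie in the bounding box, and have cost $Z\le(1+O(\eps))\OPT$. For each pair $(s,t)$:
\begin{enumerate}
\item[(a)] the walk visits the hubs of the open cells of $s$ in increasing order of $k$, and then those of $t$ in decreasing order;
\item[(b)] for each open cell $q$ of $s$, the part between $s$ and its visit to $h(q)$ lies in the range of $q$, and likewise for $t$;
\item[(c)] the whole walk lies in the box of the pair.
\end{enumerate}
\end{lemma}
\begin{proof}
For a power of two $w\ge2$, let $R=4w/\eta$. Follow the path of a terminal $s$ away from $s$. If it reaches distance $2R$ from $s$, let $e(s,w)$ be its part from the first point $x(s,w)$ at distance $w$ to the first point at distance $2R$. After subdividing $N$ this is an escape of radius $R$. Let $\phi(s,w)$ be its weight, or $0$ if it does not exist. Apply Lemma~\ref{lem:shortcut} to all these escapes.

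A point of the path lies on $e(s,w)$ for only $O(\log(1/\eta))$ values of $w$. For a random $\theta$, each $w$ is one of the $w_k$ with probability $1/\log B=\eta^2$. We can therefore fix $\theta$ so that
\begin{equation}\label{eq:phi}
\sum_s\sum_{k\ge1}\phi(s,w_k)=O(\eta^2\log(1/\eta))\,\OPT .
\end{equation}

Let $q$ be a $k$-cell with $k\ge1$. Among its terminals for which $k$ is open, let $s^*$ minimize $\phi(s^*,w_k)$, and put $h(q)=x(s^*,w_k)$. For any such terminal $s$, the point $x(s,w_k)$ is within $4w_k=\eta R$ of $h(q)$. Insert into its path, at $x(s,w_k)$, a round trip to $h(q)$ given by Lemma~\ref{lem:shortcut}. This adds weight at most $34\phi(s,w_k)/\eta$. Since $\ell>6R$, the insertions for $s$ precede those for its mate. This gives (a), and the length bound $16R$ gives (b).

For (c), let $w$ be the least $w_k\ge\ell$ with $k\ge1$, so that $w\le B\ell$. If the original path stays within $2R+\ell$ of $s$, there is nothing to do. Otherwise both $e(s,w)$ and $e(t,w)$ exist, and their starting points are within $3w$ of each other. Replace the part of the path between these points by the walk of Lemma~\ref{lem:shortcut}. This part contains no insertion, and the change adds weight at most $17(\phi(s,w)+\phi(t,w))/\eta$. In both cases the walk stays within $66B\ell/\eta$ of $s$.

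By~\eqref{eq:phi}, the total added weight is $O(\eta\log(1/\eta))\OPT=O(\eps\,\OPT)$.
\end{proof}

Cut each walk at its hub visits into $O(\log n)$ \emph{legs}, and erase loops within each leg. From now on $\fl(z)$ is the number of legs through $z$, and each edge of their union has the best type for its flow. We write $Z$ for their cost, which has not increased, so that
\begin{equation}\label{eq:share}
Z=\sum_{\text{legs }\gamma}\int_\gamma\bar f(\fl).
\end{equation}

\subsection{The Port Property}\label{sec:ports}

Let $W(\sigma)$ be the number of legs crossing an interval $\sigma$, and $X(c)$ the number crossing the boundary of a square $c$. These counts include the legs of exposed pairs. Let $Z_\rho$ be $\rho$ times the sum of $f(\fl(z))$ over the crossings $z$ with $\rho$-lines. By subadditivity,
\begin{equation}\label{eq:level}
\E Z_\rho\le2Z,\qquad \sum_c\rho f(X(c))\le2Z_\rho,\qquad \sum_\sigma\rho f(W(\sigma))\le Z_\rho ,
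\end{equation}
where $c$ ranges over the squares of side $\rho$ and $\sigma$ over any disjoint intervals on $\rho$-lines. Note that $\sum_\rho Z_\rho/\Lambda$, summed over $O(\log n)$ scales, is negligible even after multiplication by $\log\Lambda$.

The shifted grids divide each axis-parallel line into nested dyadic intervals. Of the two halves of an interval, the one with larger $W$ is \emph{heavy} and the other is \emph{light}. Ties are broken by position.

A number $x>0$ is \emph{$m$-steady} if $\bar f(x/m)\le(1+\eps)\bar f(mx)$. This says that $f$ is nearly linear on $[x/m,mx]$. A square other than a leaf is \emph{straight} if $X(c)$ is positive and $\Lambda^5$-steady. A \emph{traversal} of a square is a maximal subpath of a leg inside it.

\medskip\noindent\textsc{SatisfyPorts}:
\begin{enumerate}
\item For each port interval $\sigma$ of each non-root square, pass $\log\Lambda$ times to the heavy half. Give the square a port for $\sigma$ at the lower or left endpoint of the interval reached. Give it also a port at its corner.
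\item Cut each leg of an unexposed pair into \emph{pieces}. These are its traversals of the maximal straight squares that contain neither of its ends, and its remaining traversals of leaves.
\item Replace a piece in a straight square $c$ by a \emph{straight edge} between the ports of the intervals containing its endpoints. Use the best type for $X(c)/\Lambda^5$.
\item In a leaf without a vertex, a piece is a chord of one cable. Replace it by an edge of the same type between the corresponding ports. In a leaf with a vertex, route every piece through the corner port, to which we also move the ends of legs.
\item Two consecutive pieces meet at a point $z$ of a line. Join them through the ports of the intervals containing $z$. That is, \emph{climb} from child to parent up to the largest square with $z$ on its boundary, step to its sibling by an edge of length zero, and descend.
\item Erase loops, and call the result the \emph{image} of the leg. Give each edge that has no type yet the best type for its flow.
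\end{enumerate}
An image visits the port of an interval only if the leg crosses that interval. It enters or leaves the ports of a square and its descendants only through such a port of that square.

\begin{lemma}\label{lem:ports}
The fixed cost of the edges used, plus the weight of the images, is at most $(1+O(\eps))\OPT$ in expectation.
\end{lemma}

We prove this in three parts.

\subsubsection*{The increase in cost due to leaves and straight edges is small}

The leaves with a vertex cost $n^{O(1)}\lambda$ in total. We fix $C$ so that this is at most $\eps$, and so that $n\lambda\le\eps$. In the other leaves each chord grows by at most $2\delta\lambda$. This costs $O(\delta Z_\lambda)$.

Consider a straight square $c$ of side $\rho$, and let $X=X(c)$. Its straight edges have fixed cost $a$ and rate $r$ satisfying
\begin{equation}\label{eq:straight}
a\le f(X/\Lambda^5)\le 2f(X)/\Lambda^5,\qquad r\le\bar f(X/\Lambda^5)\le(1+\eps)\bar f(y)\quad\text{for all }y\le\Lambda^5X .
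\end{equation}
There are $O(\delta^{-2})$ such edges, so their fixed cost is negligible by~\eqref{eq:level}.

A straight edge is no longer than the piece it replaces plus the \emph{displacements} of its two endpoints to their ports. We first pay for the length of the piece, cable by cable. Suppose a cable has flow at most $\Lambda X$, fixed cost $a'$ and rate $r'$. Then $a'\le f(\Lambda X)\le2f(\Lambda^5X)/\Lambda^4$ and $f(\Lambda^5X)\le a'+r'\Lambda^5X$. So $r'\ge(1-2\Lambda^{-4})\bar f(\Lambda^5X)$, and $r\le(1+2\eps)r'$. On such cables the weight of the piece grows by a factor of at most $1+2\eps$. On a cable of larger flow, all pieces of $c$ together pay at most $rX\le2f(\Lambda X)/\Lambda\le2f(\fl)/\Lambda$ per unit length. A point lies in $O(\log n)$ squares, so this is negligible.

It remains to pay for displacements and climbing edges.

\subsubsection*{The remaining cost is charged to light intervals}

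A climbing edge from the heavy half of $\sigma$ to $\sigma$ has length at most $|\sigma|/\Lambda$. These edges are negligible by~\eqref{eq:level}. A climbing edge from a light half $\sigma'$ has length at most $2|\sigma'|$, and we say that the legs on it \emph{use} $\sigma'$.

Next let $z\in\sigma$ be an endpoint of a piece whose straight edge in $c$ survives loop erasure. Follow the descent of step 1. If $z$ always lies in the heavy half, its displacement is at most $\delta\rho/\Lambda$. An image has at most $4/\delta$ straight edges in $c$, so such displacements cost $O(rX\rho/\Lambda)=O(\rho f(X)/\Lambda)$, which is negligible. Otherwise let $\sigma'$ be the first light half containing $z$. The displacement is at most $2|\sigma'|$, and we again say that the leg \emph{uses} $\sigma'$.

Regard $\sigma'$ as a port interval of the grid square $c'$ of side $|\sigma'|/\delta$, on the side where it is used. This square may be smaller than a leaf. Let $x(\sigma')$ be the number of legs that use $\sigma'$. At most $\log\Lambda$ straight squares charge displacements to it, and each does so at most twice per leg. If $y$ legs are involved for one such square, then $y\le X$, so $ry\le2f(y)$ by~\eqref{eq:straight}. The remaining cost is therefore
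\begin{equation}\label{eq:light}
O(\log\Lambda)\sum_{\sigma'\text{ light}}|\sigma'|\,f(x(\sigma')) .
\end{equation}

Let $c^*$ be the dissection square containing $c'$ whose side is $2\Lambda$ times as large, or the root if there is none. A leg that uses $\sigma'$ has a piece in a proper subsquare of $c^*$. By the maximality in step 2,
\begin{quote}
$(**)$ if a leg uses $\sigma'$, then $c^*$ contains an end of that leg or $c^*$ is not straight.
\end{quote}

\subsubsection*{The charge to light intervals is small}

Write $u=|\sigma'|$, and let $W$ be the number of legs crossing the heavy sibling of $\sigma'$. Then $x(\sigma')\le W(\sigma')\le W$, and $\sigma'$ lies on a $(u/\delta)$-line. We may assume $x(\sigma')\ge1$. When $f$ bends near $W$, we use a potential function.

\begin{lemma}\label{lem:potential}
There is a nondecreasing subadditive function $g$, with $g(0)=0$ and $g(x)=O(\eps^{-1}\log\Lambda)f(x)$ for $x\ge1$, that has the following property. If $1\le y\le x$ and $x$ is not $\Lambda^{10}$-steady, then $g(x)+g(y)-g(x+y)\ge f(y)/4$.
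\end{lemma}
\begin{proof}
Let $m=2\Lambda^{10}$. Let $\mathcal K$ be the set of $k\ge0$ such that $2^k$ is not $m$-steady and $f(2^k)\ge1.1f(2^{k-1})$. Define
\[
g(x)=f(x)+\sum_{k\in\mathcal K}\bar f(2^k)\min(x,2^k).
\]
Each term is nondecreasing and subadditive. The terms with $2^k\le x$ equal $f(2^k)$ and grow geometrically, so they sum to $O(f(x))$. Split the other $k$ into residue classes modulo $2\log m$. If $k<k'<k''$ are in one class, then
\[
\bar f(2^{k''})\le\bar f(m2^{k'})<\bar f(2^{k'}/m)/(1+\eps)\le\bar f(2^k)/(1+\eps).
\]
So each class contributes $O(1/\eps)\,x\bar f(x)$, which proves the upper bound.

For the lower bound, let $2^k\le x<2^{k+1}$, and note that $2^k$ is not $m$-steady. Let $r\le\bar f(x)$ be the rate of the best type for $x$. The term $f$ contributes at least $f(y)-ry$. If $\bar f(y)\ge2\bar f(x)$, this is at least $f(y)/2$. If $f(2^k)<1.1f(2^{k-1})$, concavity gives $r\le0.1\bar f(2^{k-1})\le0.4\bar f(x)\le0.4\bar f(y)$, which also suffices. In the remaining case $k\in\mathcal K$, and its term contributes $\bar f(2^k)\min(y,2^k)\ge\bar f(x)y/2\ge f(y)/4$.
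\end{proof}

\paragraph{Case 1: $W$ is not $\Lambda^{10}$-steady.}
Consider vertical lines; horizontal ones are symmetric. Condition on the vertical shift. This determines the dyadic intervals and their counts on every vertical line. For an interval $\sigma$ with halves $\sigma_1,\sigma_2$, the quantity $g(W(\sigma_1))+g(W(\sigma_2))-g(W(\sigma))$ is nonnegative. Over all intervals of a line, these quantities telescope to at most $\sum_zg(\fl(z))$, where $z$ ranges over the crossings of that line. By Lemma~\ref{lem:potential}, the intervals of the line that fall in Case 1 satisfy
\[
\sum_{\sigma'}f(W(\sigma'))=O(\eps^{-1}\log\Lambda)\sum_zf(\fl(z)).
\]
Over the horizontal shift, the $(u/\delta)$-lines have density $\delta/u$. This cancels the factor $u$ in~\eqref{eq:light}. Integrating over the position of the line, Case 1 contributes $O(\delta\eps^{-1}\log\Lambda)Z$ to the expected sum.

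\paragraph{Case 2: $W$ is $\Lambda^{10}$-steady.}
For $x\le W$ we have $f(x)\le2f(W)/\Lambda^{10}+2x\bar f(W)$, as is seen by comparing $x$ with $W/\Lambda^{10}$. The first term is negligible in total by~\eqref{eq:level}. It thus suffices to charge $u\bar f(W)$ to each leg that uses $\sigma'$. These charges add up to at most $uf(W)$ for one interval. There are three kinds of legs.

\emph{(i) Legs with no end in $c^*$.} They cross the boundary of $c^*$, so there are at most $X=X(c^*)$ of them. If there are any, then $X$ is not $\Lambda^5$-steady, by $(**)$. Hence $X<W/\Lambda^5$ or $X>\Lambda^5W$. In the first case their charge is at most $uf(W)/\Lambda^5$. In the second it is at most $uf(W)\le2uf(X)/\Lambda^5$, and the intervals $\sigma'$ with this $c^*$ have total length $O(\Lambda)$ times the side of $c^*$. Both totals are negligible by~\eqref{eq:level}.

\emph{(ii) Legs with an end in $c^*$ that cross $\sigma'$ at a point $z$ at distance at least $u/\Lambda^3$ from both ends.} Since $\fl(z)\le W$, the charge is at most $u\bar f(\fl(z))$. The distance from $z$ to the nearer end lies between $u/\Lambda^3$ and $3\Lambda u/\delta$. A given point of a leg satisfies this for $O(\log\Lambda)$ values of $u$. For each of them the lines have density $\delta/u$. By~\eqref{eq:share}, the expected total is $O(\delta\log\Lambda)Z$.

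\emph{(iii) Legs that cross $\sigma'$ within distance $u/\Lambda^3$ of an end.} Their pairs are not exposed, so $\ell>u/\Lambda$ by Lemma~\ref{lem:hubs}(c). For a box $b$ of the unshifted grid of side $u$, let $Y(b)$ count the ends of legs in $b$ whose pairs have $\ell>u/\Lambda$. Lemma~\ref{lem:pack} gives
\[
\sum_buf(Y(b))=O(\Lambda\log n)Z .
\]
Suppose first that some box $b$ within distance $u$ of $\sigma'$ has $Y(b)>\Lambda^{10}W$. The whole charge for $\sigma'$ is then at most $uf(W)\le2uf(Y(b))/\Lambda^{10}$, and $b$ is charged by $O(1)$ intervals of length $u$. Otherwise an end in box $b$ is charged at most $2u\bar f(Y(b))$, by each of $O(1)$ intervals. This happens only if the end is within $u/\Lambda^3$ of a $(u/\delta)$-line, which has probability $O(\Lambda^{-3})$. The expected total for one value of $u$ is thus $O(\Lambda^{-2}\log n)Z$, and the sum over $u$ is negligible.

\medskip
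The negligible terms in Case 2 remain negligible after multiplication by $\log\Lambda$. Apart from them, \eqref{eq:light} has expectation $O(\delta\eps^{-1}\log^2\Lambda)Z=O(\eps Z)$. This proves Lemma~\ref{lem:ports}. \qed

\subsection{The Cell Property}

Concatenate the images of the legs of each unexposed pair. We add short excursions to this walk so that hubs become ports, and then choose the stops along it. To \emph{lift} a walk to side $\rho$, at the corner port of a leaf, is to follow the corner ports of its ancestors up to the one of side $\rho$, and then return.

\medskip\noindent\textsc{SatisfyCells}:
\begin{enumerate}
\item At each terminal $s$ with $\rho^*(s)>0$, lift the walk to side $\rho^*(s)/\Lambda$. This is the outermost excursion at that end of the walk. Copy the corner port at the top of the lift into the ancestors of side at most $\rho^*(s)$.
\item At each visit to the hub of a $k$-cell $q$, lift the walk to side $w_k/\Lambda$. Copy the corner port at the top of the lift into the ancestors to which $q$ is relevant.
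\item Join each copy to the copy below it, or to the original, by an edge of length zero. Give the other new edges the best types for their flows.
\end{enumerate}

\subsubsection*{{\sc SatisfyCells} maintains the port property}

If $q$ is relevant to a square containing $h(q)$, it is relevant to the child containing $h(q)$, down to side $w_k/\Lambda$. So the copies form unbroken chains. Each copy in a square corresponds to a corner label or a relevant cell. By Lemma~\ref{lem:labels}(b), a square has at most $\tau$ ports. A copy in a square of side $\rho$ is the corner of a square of side at least $\rho/(\Omega^2\Lambda^2)\ge\rho/\Lambda^3$, so its position is allowed.

\subsubsection*{The increase in cost due to {\sc SatisfyCells} is small}

If $x$ terminals visit the hub of a $k$-cell, their lifts cost $O(f(x)w_k/\Lambda)$. They have $\ell\ge w_k$, so by Lemma~\ref{lem:pack} the total is $O(Z/\Lambda)$ for each $k$.

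For step 1, fix $\rho^*$ and a side $\rho\le\rho^*/\Lambda$. The terminals concerned have $\ell>\rho$ by~\eqref{eq:active}. Group them by the boxes of the unshifted grid of side $\rho$. A box with $x$ terminals having $\ell>\rho$ contributes $O(\rho f(x))$ at this scale. It does so only if it is within $\rho^*/\Lambda$ of the lattice of spacing $\delta\rho^*$, which has probability $O((\delta\Lambda)^{-2})$. By Lemma~\ref{lem:pack}, the sum over the $O(\log^2n)$ choices of $(\rho,\rho^*)$ is negligible.

\subsubsection*{{\sc SatisfyCells} establishes the cell property}

Define the stops of a square $c$ of side $\rho$ as follows.
\begin{itemize}
\item The stop of a corner label is the corner port of that square, or its copy in $c$.
\item The stop of an interval label is the port of that interval.
\item For a $k$-cell label $q$ with $h(q)\in c$, it is the corner port of the square of side $\min(\rho,w_k/\Lambda)$ containing $h(q)$, or its copy in $c$. The copy exists by Lemma~\ref{lem:labels}(a).
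\item For a cell label $q$ with $h(q)\notin c$, it is the port of the one port interval that meets the range of $q$. This interval is unique by $(*)$.
\end{itemize}
Each stop depends only on the label.

\begin{lemma}\label{lem:order}
If copies are identified with their originals, the itinerary of each unexposed pair is a subsequence of its walk.
\end{lemma}
\begin{proof}
We locate the stops of $s$ in increasing order of squares, following the phases in Lemma~\ref{lem:labels}(c). The mate $t$ is treated symmetrically from the other end. The stops of corner labels lie in order on the lift of step 1, which begins the walk.

Suppose that $s$ has the $k$-cell label $q$ in $c$. We keep the invariant that the current stop is reached no later than the top of the lift at $h(q)$. Since $k$ never decreases, the previous stop satisfies this as well. If $h(q)\in c$, the new stop lies on that lift, no earlier than the previous one.

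If $h(q)\notin c$, then $k\ge1$ and $w_k<\rho$. The previous stop is a port of a descendant of $c$, and the walk goes on from there to the leaf of $h(q)$, outside $c$. The lifts on the way reach only squares smaller than $c$. So the walk leaves $c$ along the image of a leg, through the port of an interval that this leg crosses. By Lemma~\ref{lem:hubs}(b) that interval meets the range of $q$. Its port is the new stop.

By Lemma~\ref{lem:hubs}(a), all the stops of $s$ located so far precede all those of $t$. The mates now pass to interval labels at the same scale. Consider their two disjoint squares at such a scale $\rho$, and the part of the walk between their previous stops. By $(*)$ we have $\ell<\rho$, so all lifts reach only smaller squares. This part of the walk must leave the square of $s$ and afterward enter the square of $t$, both along images of legs. By Lemma~\ref{lem:hubs}(c) it does so through the ports of the intervals that meet the box of the pair. These are the two new stops, in the right order.
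\end{proof}

By Lemma~\ref{lem:order}, the distances along an itinerary add up to at most the weight of the walk. The value of the conforming solution is therefore bounded by the cost in Lemma~\ref{lem:ports} plus the negligible cost of the lifts. This completes the proof of Theorem~\ref{thm:structure}.

\subsection{Proof of Theorem~\ref{thm:main}}

Discretizing and choosing cable types lose a factor of $1+O(\eps)$. Lemma~\ref{lem:exposed} routes the exposed pairs at negligible cost. Theorems~\ref{thm:structure} and~\ref{thm:dp} route the other pairs between the corners of their leaves at expected cost $(1+O(\eps))\OPT$. Joining the terminals to these corners costs $O(n\lambda)=O(\eps)$. By subadditivity, the union costs no more than the sum of these parts.

The excess over $\OPT$ is nonnegative and has expectation $O(\eps\,\OPT)$. Markov's inequality, with $\eps$ divided by a suitable constant, gives the stated guarantee. The running time is a fixed polynomial in $n$ once $n$ exceeds a function of $\eps$, and so it is $C(\eps)\,n^{O(1)}$ in general. \qed

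\section{Conclusion}

We have shown that buy-at-bulk network design in the plane has an approximation scheme for every concave cost function and arbitrary pairs. The cell idea of Borradaile, Klein and Mathieu thus extends from connectivity to problems in which every path pays for the distance it travels. The constant $C(\eps)$ is very large, and we have made no attempt to reduce it.

Three questions remain. Our proof uses the plane in Lemma~\ref{lem:planar} and in counting labels, and does not cover higher dimensions. It assumes polynomially bounded demands. Finally, when capacity is bought in whole cables it gives only a factor of $2+\eps$, and we do not know whether that model has an approximation scheme.

\end{document}
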